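# Sampling polytopes in a sublinear number of iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample almost uniformly from any polytope with $m$ constraints in $\mathbb R^d$ in $\widetilde O(d^{7/8})$ iterations, with no warm start and no rounding assumption. From a warm start in isotropic position we use $\widetilde O(\sqrt d)$ iterations, the iteration count of the Lee–Sidford interior-point method for linear programming. The dependence on $m$ and on the accuracy is polylogarithmic.

## 1. Introduction

Let $K=\{x\in\mathbb R^d:s_i(x)>0,\ 1\le i\le m\}$ be nonempty and bounded, where $s_i(x)=a_i^Tx-b_i$ and $a_i\ne0$. One can optimize over $K$ in $\widetilde O(\sqrt d)$ iterations [LS19]. How close sampling can come to this has been open since the Dikin walk was introduced [KN12].

An *iteration* is a constant number of matrix products, inversions, Cholesky factorizations and entrywise operations, of total cost $O(md^{\omega-1})$. We work in real arithmetic. The previous bounds, up to logarithmic factors, are as follows.

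| Method | Iterations | Start |
|---|---|---|
| Dikin walk [KN12] | $md$ | warm |
| Riemannian Hamiltonian Monte Carlo (RHMC) [LV18] | $md^{2/3}$ | cold |
| RHMC, hybrid barrier, exact flow assumed [GKV24] | $m^{1/3}d^{4/3}$ | cold |
| Lee–Sidford Dikin walk [Koo26] | $d^{41/16}$ | cold |
| Lee–Sidford Dikin walk [CK26, Lu26] | $d^2$ | warm |
| Functional stochastic localization [GSTY26] | $m$ | cold |

Since $m>d$, none of these is sublinear. Those with polylogarithmic dependence on $m$ are at least quadratic.

**Theorem 1 (cold start).** Given $x_0,r,R$ with $B(x_0,r)\subset K\subset B(x_0,R)$, one can output a point within total variation $\varepsilon\in(0,1)$ of the uniform law on $K$ in
$$\big(d^{7/8}+\sqrt d\,\log(R/r)\big)\,\mathrm{polylog}(m/\varepsilon)$$
iterations.

**Theorem 2 (warm start).** Let $\Sigma$ be the covariance of the uniform law on $K$. Suppose we are given a matrix $P$ with $\Sigma^{-1}\preceq P\preceq\gamma\Sigma^{-1}$, and a random point whose density is at most $W$ times the uniform density. Then $\sqrt d\,\gamma^{1/4}\,\mathrm{polylog}(mW\gamma/\varepsilon)$ iterations suffice.

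The arithmetic cost in Theorem 1 is $\widetilde O(md^{\omega-1/8})$, compared with $\widetilde O(m^2d^{\omega-1})$ in [GSTY26]. The improvement in Theorem 2 concerns the iteration count only. In a rounded body, billiard dynamics [Rnd26, Appendix C] has cheaper steps, but makes order $d$ reflections per unit time already in the cube. We do not claim that either exponent is optimal.

**Method.** We start from the idea of Lu [Lu26], which builds on Kook [Koo26]. One bounds derivatives of Lewis weights of *all* orders independently of the dimension and shows that Gaussian contractions lose no power of $d$. Truncating at logarithmic order then absorbs any remaining polynomial loss. Lu applies this to straight Dikin steps. We apply it to Hamiltonian trajectories, which are about $\sqrt d$ times longer (Sections 3 and 5).

Three further ingredients give sublinear bounds.

- We add a constant matrix, a *ridge*, to the Lee–Sidford metric. A typical point then feels the boundary in only a few directions (Section 6).
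- We apply strong friction only in those directions, so that motion in the others is ballistic (Section 4).
- We obtain a partial rounding from polylogarithmically many samples (Section 7).

The relaxation argument uses Chatterjee's singular value gap [Cha23, Rel26] and the test-function approach to hypocoercivity [DMS15, CLW23]. The annealing follows the scheme of [LV18].

## 2. Conventions and tools

Put $N=10m/\varepsilon$ for Theorem 1 and $N=10mW\gamma/\varepsilon$ for Theorem 2, and let $\ell=\log N$. For numbers or symmetric matrices, $A\lesssim B$ means $A\le\ell^{O(1)}B$, and $\asymp$ means both inequalities. The letters $C,c$ denote constants, and $|u|_S^2=u^TSu$.

A law is *warm* for $\pi$ if it is at most $N^{O(1)}\pi$. An error is *negligible* if adjusting constants makes it smaller than any prescribed power of $1/N$. Only $N^{O(1)}$ such errors will occur. Distances between laws are in total variation.

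We use the matrix Chernoff bound [Tro12] and the following facts about a log-concave law $\pi\propto e^{-V}$ on $\mathbb R^n$ with covariance $\Sigma$.

- **Brascamp–Lieb:** $\mathrm{Var}f\le\mathbb E|\nabla f|^2_{(\nabla^2V)^{-1}}$, if $V$ is smooth with positive definite Hessian on its convex domain.
- **Klartag [Kla23]:** $\mathrm{Var}f\le C\log(2n)\,\mathbb E|\nabla f|_\Sigma^2$.
- **Slicing [KL25]:** if $\Sigma=I$, the density is at most $C^n$.
- **Varentropy [FMW16]:** $\mathrm{Var}\,V\le n$.
- **One dimension:** a log-concave variable $s$ has $\mathbb Es^4\le C(\mathbb Es^2)^2$. If $s\ge0$, then $\mathrm{Var}\,s\le(\mathbb Es)^2$ and $\mathbb P(s\le t\,\mathbb Es)\le Ct$.

**Lemma 3.** If $V$ is smooth and convex on $K$ and $0\preceq B\lesssim\Sigma^{-1}$, then $\mathrm{Var}f\lesssim\mathbb E|\nabla f|^2_{(\nabla^2V+B)^{-1}}$.

*Proof* (compare [CCSW22]). We may assume $\Sigma=B=I$. Let $y=x+\xi$ with $\xi$ standard Gaussian, and let $F(y)=\mathbb E[f|y]$. Since $\mathrm{Cov}(x|y)\preceq I$,
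$$|\nabla F|^2=|\mathrm{Cov}(f,x|y)|^2\le\mathrm{Var}(f|y).$$
Klartag's bound for the law of $y$ gives $\mathrm{Var}f=\mathrm{Var}F+\mathbb E\,\mathrm{Var}(f|y)\lesssim\mathbb E\,\mathrm{Var}(f|y)$. Apply Brascamp–Lieb conditionally on $y$. ∎

## 3. The ridge Lee–Sidford barrier

Let $q$ be a power of two that is a sufficiently large constant multiple of $\ell$, and write $\hat a_i=a_i/s_i(x)$. For a constant matrix $\Lambda\succeq0$ define
$$\phi_\Lambda(x)=\min_{M\succ0}\Psi_x(M),\qquad \Psi_x(M)=\mathrm{tr}(\Lambda M)-\log\det M+\frac1q\sum_i(\hat a_i^TM\hat a_i)^q .$$
The function $\Psi_x$ is coercive with positive definite Hessian. Its minimizer $M=g_\Lambda^{-1}$ is therefore unique and analytic in $x$, and satisfies
$$g_\Lambda=\Lambda+h_\Lambda,\qquad h_\Lambda=\sum_i\tau_i^{q-1}\hat a_i\hat a_i^T,\qquad\tau_i=\hat a_i^TM\hat a_i. \tag{1}$$
For $\Lambda=0$ this is the $\ell_{2q}$ Lee–Sidford metric $g_0=h_0$.

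Call linear coordinates *normalized at $x$* if the metric at $x$ is $I$. In such coordinates put $w_i=\tau_i^q$ and $k_i=\hat a_i/\sqrt{\tau_i}$. Then
$$|k_i|=1,\qquad h_\Lambda=\sum_iw_ik_ik_i^T\preceq I,\qquad\tau_i\le1,\qquad\sum_iw_i\le d.$$
For every tensor $Y$ of order $n\ge1$, with $|\cdot|$ the Hilbert–Schmidt norm,
$$\sum_iw_i\langle k_i^{\otimes n},Y\rangle^2\le\sum_iw_i|Y(k_i,\cdot)|^2\le|Y|^2. \tag{2}$$

**Lemma 4.** Dropping the subscript $\Lambda$, we have:

(a) $h-m2^{-q}g\preceq\nabla^2\phi\preceq6q\,h$.

(b) $\nabla\phi=-2\sum_iw_i\hat a_i$ and $(D\phi[u])^2\le2d\,D^2\phi[u,u]$.

(c) For symmetric $Y$, $\ |\mathrm{tr}(Dg[u]Y)|\le2q\,|u|_h\big(\sum_i\tau_i^{q-2}(\hat a_i^TY\hat a_i)^2\big)^{1/2}$.

*Proof.* Normalize at $x$. For a variation $(u,E)$ of $(x,M)$ put $\sigma_i=\hat a_i^Tu$ and $e_i=k_i^TEk_i$. Write $\langle\sigma,e\rangle_w=\sum w_i\sigma_ie_i$. The second derivative of $\Psi$ in the direction $(u,E)$ is
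$$|E|^2-\|e\|_w^2+q\|e-2\sigma\|_w^2+2\|\sigma\|_w^2 ,$$
and its minimum over $E$ is $D^2\phi[u,u]$. By (2), and by taking $E=0$,
$$2\|\sigma\|_w^2\le D^2\phi[u,u]\le(4q+2)\|\sigma\|_w^2 .$$
Splitting the indices at $\tau_i=1/2$ gives $\|\sigma\|_w^2\le|u|_h^2\le2\|\sigma\|_w^2+m2^{-q}|u|^2$. This proves (a). The envelope theorem and Cauchy–Schwarz give (b).

For (c), take $E=DM[u]=-Dg[u]$. Differentiating (1) gives
$$Dg[u]=\sum_iw_iz_ik_ik_i^T,\qquad z=(q-1)e-2q\sigma. \tag{3}$$
Thus $\langle z,e\rangle_w=-|E|^2\le0$, so $\|z\|_w^2\le-2q\langle z,\sigma\rangle_w$. Hence $\|z\|_w\le2q|u|_h$, and Cauchy–Schwarz in (3) proves (c). ∎

### Derivatives of all orders

For a tensor $\Theta$ with at least two legs (indices), let $\|\Theta\|_*$ be the largest operator norm of a matrix obtained by splitting the legs into two nonempty groups. Legs are measured in the metric at the current point. We use three properties.

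**(T1)** If $\Theta$ and $\Theta'$ are contracted along at least one pair of legs and each keeps a free leg, then $\|\Theta\cdot\Theta'\|_*\le\|\Theta\|_*\|\Theta'\|_*$.

Indeed, split the free legs into inputs and outputs. One of the tensors, say $\Theta$, has an input while the other has an output. The matrix then factors as $(I\otimes\Theta')(\Theta\otimes I)$. This uses only splittings of $\Theta$ and $\Theta'$ that keep the contracted legs together.

**(T2)** If at least one leg of $\Theta$ is contracted with $Z$ and at least one stays free, then $|\Theta\cdot Z|\le\|\Theta\|_*|Z|$.

**(T3)** If $|c_i|\le1$ and $n\ge2$, then $\|\sum_iw_ic_ik_i^{\otimes n}\|_*\le1$. This follows from (2) and Cauchy–Schwarz.

**Lemma 5.** For all $j\ge1$, both $\|D^jg_\Lambda\|_*$ and $\|D^{j+1}\phi_\Lambda\|_*$ are at most $j!\,(Cq^5)^j$.

*Proof.* Normalize at $x$ and write $M(x+u)=I+E$, with $E=\sum_{j\ge1}E_j[u^{\otimes j}]$. Equation (1) becomes
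$$(I+E)^{-1}=\Lambda+\sum_iw_i(1+e_i)^{q-1}(1+\sigma_i)^{-2q}k_ik_i^T,$$
where $e_i=k_i^TEk_i$ and $\sigma_i=\sqrt{\tau_i}\,k_i^Tu$. Let $\mathcal GE=\sum w_ie_ik_ik_i^T$. By (2), $0\preceq\mathcal G\preceq I$ as an operator on matrices. Expanding, we obtain $(I+(q-1)\mathcal G)E=U$, where
$$U=\sum_{n\ge2}(-E)^n-\sum_{(n,l)\ne(0,0),(1,0)}\binom{q-1}n\binom{-2q}l\sum_iw_ie_i^n\sigma_i^lk_ik_i^T.$$
The degree-$j$ coefficient $U_j$ involves only $E_1,\dots,E_{j-1}$.

The operator $(I+(q-1)\mathcal G)^{-1}$ is a contraction. So every splitting of $E_j$ that keeps its two matrix legs together has norm at most $\|U_j\|_*$. By (T1) and (T3), $\|\mathcal GE_j\|_*\le\|U_j\|_*$. Since $E_j=U_j-(q-1)\mathcal GE_j$, we get $\|E_j\|_*\le q\|U_j\|_*$. This step is a tensor version of the resolvent argument in [Lu26].

Put $t_J=\sum_{j\le J}\rho^j\|E_j\|_*$. Applying (T1) and (T3) to $U$, with $t=t_{J-1}$, gives
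$$t_J\le q\Big[\frac{t^2}{1-t}+(1+t)^{q-1}(1-\rho)^{-2q}-1-(q-1)t\Big]\le C(q^3t^2+q^2\rho),$$
provided $qt,q\rho\le1/4$. Choose $c$ small and then $\rho=c'q^{-5}$ with $c'$ small. By induction, $t_J\le cq^{-3}$ for all $J$.

The same termwise estimate now applies to
$$g(x+u)=(I+E)^{-1},\qquad \nabla\phi(x+u)=-2\sum_iw_i\sqrt{\tau_i}\,(1+e_i)^q(1+\sigma_i)^{-2q-1}k_i .$$
In each series, the norms of the nonconstant coefficients, weighted by $\rho^j$, sum to at most $1$. ∎

For $\Lambda=0$, algorithms for the next task appear in [FLPS22, Lew26].

**Lemma 6.** One can compute $g_\Lambda(x)$ to relative accuracy, and $\phi_\Lambda(x)$ to additive accuracy, $\exp(-\ell^{O(1)})$ in $\ell^{O(1)}$ iterations.

*Proof.* Start from $M_0=(\Lambda+\sum\hat a_i\hat a_i^T)^{-1}$. Since $M_0^{-1}\preceq(m+1)g_\Lambda$, the initial optimality gap is $N^{O(1)}$. Take coordinates in which the current iterate is $I$, and put $Q=\Lambda+\sum|\hat a_i|^{2q-2}\hat a_i\hat a_i^T$. For all $M\succ0$,
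$$\mathrm{tr}\,Q(M-I)\le\Psi_x(M)-\Psi_x(I)+\log\det M\le\tfrac1q\mathrm{tr}\,Q(M^q-I).$$
The left inequality is convexity. The right one uses $M-I\preceq(M^q-I)/q$ and $(k^TMk)^q\le k^TM^qk$ for unit $k$.

So the gap is at most $\Delta=\mathrm{tr}(Q-I)-\log\det Q$, and moving to $M=Q^{-1/q}$ reduces it by at least $\Delta/q$. The left inequality, applied at the minimizer, converts a small gap into relative accuracy.

The root is computed by repeated Newton iterations for the square root. These take $\ell^{O(1)}$ steps because the spectrum of $Q$ at step $t$ lies in $[N^{-O(q+t)},N^{O(1)}]$. Indeed, $\Delta$ is at most $q$ times the gap, which gives the upper bound. Initially $Q\succeq(2m)^{-q}I$, and the upper bound shows that each step lowers the least eigenvalue by a factor of at most $N^{O(1)}$. ∎

## 4. Hamiltonian dynamics with anisotropic friction

We use three systems. Each consists of a target $\pi\propto e^{-V}$, a metric $g$, a friction matrix $\Gamma$, a constant matrix $B$ and a time scale $T$.

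| | $V$ | $g$ | $\Gamma$ | $B$ | $T$ |
|---|---|---|---|---|---|
| I | $\alpha\phi_0$ | $\max(1,\alpha)g_0$ | $g$ | $0$ | $\max(1,1/\alpha)$ |
| II | $\beta\phi_\Lambda$ | $g_\Lambda$ | $h_\Lambda+\beta\Lambda$ | $\beta^2\Lambda$ | $1/\beta$ |
| III | $\alpha\phi_0+\beta\phi_\Lambda$ | $g_0+Lg_\Lambda$ | $L^{-1/2}g_0+L^{1/2}(h_\Lambda+\beta\Lambda)$ | $\beta^2\Lambda$ | $(\alpha\beta)^{-1/2}$ |

Here $N^{-O(1)}\le\alpha\le N^{O(1)}$ and $4m2^{-q}\le\beta\le1$. In III we require $L=\beta/\alpha\ge1$. Throughout Sections 4 and 5 we assume
$$B\lesssim\mathrm{Cov}(\pi)^{-1}. \tag{4}$$

**Lemma 7.** Each system has the following properties, with $\kappa=Cq^5$ and tensors measured in $g$.

**(A1)** $g/T\preceq\Gamma\preceq g$ and $\Gamma\asymp T\mathcal H$, where $\mathcal H=\nabla^2V+B$.

**(A2)** $|\mathrm{tr}(Dg[u]Y)|\lesssim|u|_\Gamma\,\mathrm{tr}(\Gamma YgY)^{1/2}$ for symmetric $Y$.

**(A3)** $\|D^jg\|_*$ and $\|D^{j+1}V\|_*$ are at most $j!\kappa^j$ for $j\ge1$. Also $|\nabla V|_{g^{-1}}\le N^{O(1)}$, and $g$ is within factors $N^{O(1)}$ of $B+\sum\hat a_i\hat a_i^T$.

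*Proof.* Lemma 4(a) gives $\nabla^2\phi_0\asymp g_0$ and $\nabla^2\phi_\Lambda+\beta\Lambda\asymp h_\Lambda+\beta\Lambda$. Then (A1) is read off the table. Property (A3) follows from (1) and Lemmas 4(b) and 5. Here we use that enlarging the metric by a factor at least $a\ge1$ divides the norm of a covariant $n$-tensor by at least $a^{n/2}$.

For (A2), combine Lemma 4(c) with
$$(\hat a_i^TY\hat a_i)^2\le|\hat a_i|_{g^{-1}}^2\,\hat a_i^TYgY\hat a_i .$$
For a summand $ag_\Lambda$ of $g$ we have $|\hat a_i|^2_{g^{-1}}\le\tau_i/a$. Its contribution is at most $2q\sqrt a\,|u|_{h_\Lambda}\mathrm{tr}(h_\Lambda YgY)^{1/2}$. This suffices when $\Gamma\succeq\sqrt a\,h_\Lambda$, which covers every summand except $g_0$ in III.

For that summand use $|\hat a_i|^2_{g^{-1}}\le1/L$. Splitting its indices at $\tau_i=1/2$ gives $\sum\tau_i^{q-2}\hat a_i\hat a_i^T\preceq3g_0$. The contribution is at most $2q\sqrt{3/L}\,|u|_{g_0}\mathrm{tr}(g_0YgY)^{1/2}$, and $\Gamma\succeq L^{-1/2}g_0$. ∎

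By (A3) there are compactly supported cutoffs $\chi_n\uparrow1$ with $\sup|\nabla\chi_n|_{g^{-1}}\to0$. One can take functions of $-\frac1n\sum\log s_i$.

For a tensor field $Z$ write $\|Z\|^2=\mathbb E_\pi|Z|^2$. If $Z$ has one vector leg $a$, put $\delta Z=\partial_aZ^a-(\partial_aV)Z^a$. Repeated indices are summed, and $D,\partial$ always denote ordinary derivatives.

**Lemma 8.** If $Z$ is smooth with one vector leg and $n$ covector legs, then $\|\delta Z\|\le C(\|DZ\|+(n+1)\kappa\|Z\|)$.

*Proof.* By the cutoffs and Fatou's lemma we may assume compact support. Let $\langle\cdot,\cdot\rangle$ be the inner product on the covector legs, and let $\langle\cdot,\cdot\rangle_a$ be its derivative in $x^a$. Two integrations by parts give
$$\|\delta Z\|^2=\mathbb E\big[\langle\partial_bZ^a,\partial_aZ^b\rangle+\partial_{ab}V\langle Z^a,Z^b\rangle+\langle Z^a,\partial_aZ^b\rangle_b-\langle Z^a,\delta Z\rangle_a\big]. \tag{5}$$
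By (T2), the right side is at most $\|DZ\|^2+\kappa\|Z\|^2+n\kappa\|Z\|(\|DZ\|+\|\delta Z\|)$. Solve for $\|\delta Z\|$. ∎

### The process

Let $H(x,p)=V+\frac12\log\det g+\frac12p^Tg^{-1}p$ and $\mu\propto e^{-H}$. Under $\mu$, $x\sim\pi$ and $p|x\sim\mathcal N(0,g(x))$. Hamilton's equations are
$$\dot x=v:=g^{-1}p,\qquad \dot p^Tu=-DV[u]+\tfrac12\mathrm{tr}\big(Dg[u](vv^T-g^{-1})\big). \tag{6}$$
The sublevel sets of $H$ are compact, so the flow exists for all time. It preserves $\mu$, and its generator $\mathcal L$ is skew-adjoint on $L^2(\mu)$.

We follow the flow, and apply a *kick* at the times of a Poisson process of rate $\lambda$, where $1\le\lambda\lesssim1$. A kick has two parts, applied in this order.

- $\mathcal M$: with $p$ fixed, make two Metropolis–Hastings steps for $\mu$. Each proposes $x'$ uniformly in $\{|x'-x|_{g(x)}\le\eta\}$, where $\eta$ is negligible.
- $\mathcal O$: with $x$ fixed, replace $p$ by $(I-\Gamma g^{-1})p+\mathcal N(0,\,2\Gamma-\Gamma g^{-1}\Gamma)$.

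The move $\mathcal M$ serves only to absorb numerical errors. Both kernels are $\mu$-reversible and positive semidefinite. Write $\mathcal E_{\mathcal O}(F)=\langle F,(I-\mathcal O)F\rangle$, and similarly $\mathcal E_{\mathcal M}$.

In coordinates with $g(x)=I$ and $\Gamma(x)=\mathrm{diag}(\Gamma_a)$, the Hermite polynomial in $p$ with multi-index $(n_a)$ is an eigenfunction of $\mathcal O$ with eigenvalue
$$\prod_a(1-\Gamma_a)^{n_a}. \tag{7}$$
The generator of the process is $\mathcal A=\mathcal L+\lambda(\mathcal M\mathcal O-I)$.

**Proposition 9.** Every mean-zero $F$ in the domain of $\mathcal A$ satisfies $\|F\|\lesssim T\|\mathcal AF\|$.

*Proof.* Put $\mathcal D=\mathcal E_{\mathcal O}(F)+\mathcal E_{\mathcal M}(\mathcal OF)$. Then
$$\mathcal D\le\|F\|^2-\|\mathcal M\mathcal OF\|^2\le2\langle F,F-\mathcal M\mathcal OF\rangle\le2\|F\|\|\mathcal AF\|. \tag{8}$$
By (7) and (A1), $\|F-\mathbb E[F|x]\|^2\le T\mathcal D$. It remains to bound $\mathbb E[F|x]$.

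*Test functions.* For $u\in C_c^\infty(K)$ put $X=\mathcal H^{-1}\nabla u$ and $f=\delta X$. Such $f$ are dense among the mean-zero functions in $L^2(\pi)$. Indeed, a function $\varphi$ orthogonal to all of them solves $\delta(\mathcal H^{-1}\nabla\varphi)=0$ and is therefore smooth. Then
$$\mathbb E\chi_n^2|\nabla\varphi|^2_{\mathcal H^{-1}}\le4\,\mathbb E\varphi^2|\nabla\chi_n|^2_{\mathcal H^{-1}}\to0,$$
so $\varphi$ is constant.

By Lemma 3, $\mathbb E|X|_{\mathcal H}^2=-\mathbb E[uf]\lesssim(\mathbb E|X|^2_{\mathcal H})^{1/2}\|f\|$. With (A1) this gives
$$\mathbb E|X|_\Gamma^2\lesssim T\|f\|^2,\qquad\mathbb E|X|_g^2\lesssim T^2\|f\|^2. \tag{9}$$
The matrix $\mathcal H\,DX=\nabla^2u-D^3V[X]$ is symmetric, so $\mathrm{tr}((DX)^2)=\|\mathcal H^{1/2}DX\,\mathcal H^{-1/2}\|_{\mathrm F}^2$. Identity (5) with $n=0$, the convexity of $V$, and (A1) give
$$\mathbb E\|\Gamma^{1/2}DX\,\Gamma^{-1/2}\|_{\mathrm F}^2\lesssim\|f\|^2. \tag{10}$$

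Let $G=p^TX$. By (7) and (9),
$$\|G\|\lesssim T\|f\|,\qquad\mathcal E_{\mathcal O}(G)=\mathbb E|X|_\Gamma^2\lesssim T\|f\|^2 .$$
Across a proposal ellipsoid, $g$ and $\pi$ change by factors $1\pm\eta N^{O(1)}$. Hence for $x\sim\pi$ and $t\in[0,1]$, the point $x+t(x'-x)$ has density at most $C\pi$. Together with (10) this gives
$$\mathcal E_{\mathcal M}(G)\le\mathbb E|X(x')-X(x)|^2_{g(x)}\le C\eta^2\|DX\|^2\lesssim T\|f\|^2.$$

*The second chaos.* By (6), $\mathcal LG=f+Q$, where
$$Q=\mathrm{tr}\big((g\,DX+\tfrac12Dg[X])(vv^T-g^{-1})\big).$$
Normalize at $x$. Let $\mathrm{tr}(Y(pp^T-I))$, with $Y$ symmetric, be the second Hermite component of $F(x,\cdot)$. Since $1-(1-\Gamma_a)(1-\Gamma_b)\ge\Gamma_a$, formula (7) gives $\mathbb E\,\mathrm{tr}(\Gamma Y^2)\le\mathcal D$. Moreover,
$$\mathbb E[FQ|x]=2\,\mathrm{tr}(Y\,DX)+\mathrm{tr}(Y\,Dg[X]).$$
Because $I/T\preceq\Gamma\preceq I$,
$$|\mathrm{tr}(Y\,DX)|\le\sqrt T\,\|\Gamma^{1/2}DX\,\Gamma^{-1/2}\|_{\mathrm F}\,\mathrm{tr}(\Gamma Y^2)^{1/2}.$$
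The other term is bounded by (A2). Thus (9) and (10) give $|\langle F,Q\rangle|\lesssim\sqrt{T\mathcal D}\,\|f\|$.

*Conclusion.* Skew-adjointness of $\mathcal L$ gives
$$-\langle F,f\rangle=\langle\mathcal AF,G\rangle+\lambda\langle(I-\mathcal O)F,G\rangle+\lambda\langle(I-\mathcal M)\mathcal OF,G\rangle+\langle F,Q\rangle .$$
By Cauchy–Schwarz for the two Dirichlet forms, $|\langle F,f\rangle|\lesssim(T\|\mathcal AF\|+\sqrt{T\mathcal D})\|f\|$. Taking the supremum over $f$ bounds $\|\mathbb E[F|x]\|$. With (8) we obtain
$$\|F\|\lesssim T\|\mathcal AF\|+\sqrt{T\|F\|\|\mathcal AF\|},$$
which implies the claim. ∎

Let $\mathcal P=S^{-1}\int_0^Se^{t\mathcal A}dt$. Then $\|\mathcal A\mathcal PF\|\le2\|F\|/S$. So for a suitable $S\lesssim T$, the operator $\mathcal P$ has norm at most $1/2$ on mean-zero functions, and so does its adjoint. Run the process from a warm start for the sum of $O(\ell)$ independent times, each uniform in $[0,S]$. The resulting law is at negligible distance from $\mu$.

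## 5. Simulation by expansions of logarithmic order

**Lemma 10.** For every constant covector $\theta$ and every $J\ge1$,
$$\|\mathcal L^{J+1}(\theta^Tx)\|_{L^2(\mu)}\le(CJ^3\kappa)^J\big(\mathbb E|\theta|^2_{g^{-1}}\big)^{1/2}.$$

*Proof.* For a covariant $n$-tensor field $Z$, let $I_n(Z)$ be its pairing with the Wick power ${:}v^{\otimes n}{:}$ of $v\sim\mathcal N(0,g^{-1})$. It depends only on the symmetrization of $Z$, and $\|I_n(Z)\|\le\sqrt{n!}\,\|Z\|$.

In this proof, $\nabla$ is the Levi-Civita derivative of $g$, with Christoffel symbols $\mathsf C$, and $\nabla^*$ is its adjoint in $L^2(\pi)$. Equation (6) says $\nabla_vv=-\mathrm{grad}(V+\frac12\log\det g)$. The tensor $g^{-1}$ is parallel. So the Hermite recurrence gives, for symmetric $Z$,
$$\mathcal LI_n(Z)=I_{n+1}(\nabla Z)-nI_{n-1}(\nabla^*Z). \tag{11}$$
Here $\nabla Z$ is $DZ$ minus $n$ contractions of $\mathsf C$ with $Z$ along one leg. Let $Z^\sharp$ be $Z$ with its first leg raised. Then $-\nabla^*Z$ is $\delta Z^\sharp$ minus $n-1$ contractions of $\mathsf C$ with $Z^\sharp$ along two legs. The trace term $\mathsf C^a_{ac}=\frac12\partial_c\log\det g$ has cancelled against the Riemannian volume factor. Thus (T2) applies to every remaining contraction.

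Take $\rho=c/\kappa$. By (A3), (T1) and the Neumann series, $\sum_j\rho^j\|D^j\Theta\|_*/j!$ is at most $C$ for $\Theta=g^{-1}$, and at most $C\kappa$ for $\Theta=\mathsf C$. Define
$$[Z]_r=\sum_{j=0}^r\frac{\rho^j}{j!}\|D^jZ\| .$$
For $n,r\le J$ we have the following bounds.

- $[DZ]_{r-1}\le(J/\rho)[Z]_r$.
- By the Leibniz rule and (T2), raising a leg multiplies $[\cdot]_r$ by at most $C$. Contracting with $\mathsf C$ multiplies it by at most $C\kappa$.
- $[\delta Z^\sharp]_{r-1}\le CJ\kappa[Z^\sharp]_r$. To see this, apply Lemma 8 to $\delta D^jZ^\sharp$. Its difference from $D^j\delta Z^\sharp$ consists of $\binom jl$ contractions $D^{l+1}V\cdot D^{j-l}Z^\sharp$ for each $l\ge1$. These contribute at most $\sum_{l\ge1}(\rho\kappa)^l[Z^\sharp]_r$.

Hence $[\nabla Z]_{r-1}+[\nabla^*Z]_{r-1}\le CJ\kappa[Z]_r$. Symmetrization does not increase these norms.

Now $\mathcal L(\theta^Tx)=I_1(\theta)$ and $[\theta]_J=\|\theta\|$. Apply (11) $J$ times. This gives at most $2^J$ terms, each with coefficient at most $J^J$ and order at most $J+1$. The bound follows. ∎

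**Proposition 11.** For each system satisfying (4), a warm start can be turned into a sample at negligible distance from $\pi$ in $\lesssim T$ iterations.

*Proof.* Put $J=\lceil C'\ell\rceil$, $t_0=1/(2CJ^3\kappa)$ and $\lambda=C'\ell/t_0$, with $C'$ large. Draw $p\sim\mathcal N(0,g(x))$. Consider the process of Section 4, run for the random time specified there and followed by one last kick. Except with negligible probability, it has $\lesssim T$ flow segments, each of length at most $t_0$. The algorithm replaces each segment $x_t$ by its Taylor polynomial $\tilde x_t$ of degree $J$, and omits the Metropolis filters.

*Accuracy.* Start a segment from $\mu$. Taylor's formula, invariance of $\mu$ and Lemma 10 give, for $t\le t_0$,
$$\mathbb E\big[|\theta^T(\tilde x_t-x_t)|+|\theta^T(\dot{\tilde x}_t-\dot x_t)|\big]\le2^{1-J}\big(\mathbb E|\theta|^2_{g^{-1}}\big)^{1/2}.$$
Apply this to each $a_i$ and to each column of $B^{1/2}$. By (A3), the right side is at most $2^{-J}N^{O(1)}\mathbb Es_i$ in the first case and $2^{-J}N^{O(1)}$ in the second.

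Since $x_t\sim\pi$ is log-concave, all $s_i(x_t)\ge N^{-O(1)}\mathbb Es_i$ except with negligible probability. Take $C'$ large. By (A3) and Markov's inequality, the position and momentum errors are then at most $\eta^2$ in the local norms, except with negligible probability. Conditionally on the kick times, the exact process remains warm. So the same conclusion holds on all of its segments.

*Coupling.* Suppose the exact and simulated states agree at the start of a segment, and are within $\eta^2$ at its end. Their first proposals are within total variation $\eta N^{O(1)}$. By (A3), the exact filters reject with probability at most $\eta N^{O(1)}(1+|p|^2_{g^{-1}})$. Also $|p|_{g^{-1}}\le N$ except with negligible probability. So the positions can be coupled to agree after $\mathcal M$.

The noise in $\mathcal O$ has covariance at least $g/T$, so the momenta can then be coupled to agree as well. Each coupling fails with negligible probability. In particular, numerical errors do not propagate from one segment to the next.

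*Cost.* By (3), the covector $u\mapsto\mathrm{tr}(Dg_\Lambda[u]Y)$ equals $-2q\sum_i\tau_i^{q-1}(\hat a_i^TZ\hat a_i)\hat a_i$, where
$$Z+(q-1)M\Big(\sum_i\tau_i^{q-2}(\hat a_i^TZ\hat a_i)\hat a_i\hat a_i^T\Big)M=Y. \tag{12}$$
Thus (6) is a rational matrix expression in $x$, $p$ and at most two pairs $(M,Z)$ defined by (1) and (12).

Obtain $M$ at $t=0$ from Lemma 6, and compute all power series in $t$ order by order. Each new coefficient of $M$ or $Z$ solves a linear system whose operator, in normalized coordinates, is $I+(q-1)\mathcal G$. This operator has condition number at most $q$, and applying it costs one iteration. Richardson iteration therefore solves the system in $\ell^{O(1)}$ iterations.

The recursion has $J$ levels, and its normalized entries have size $N^{O(J)}$. So precision $\exp(-\ell^{O(1)})$ suffices. The same precision implements the kicks with negligible error. ∎

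## 6. A typical point feels few directions

For $\Lambda\succ0$ put $\bar\phi_\Lambda=\phi_\Lambda-d-\log\det\Lambda$. This function is nonnegative and affine invariant. It is nonincreasing in $\Lambda$, since its gradient in $\Lambda$ is $g_\Lambda^{-1}-\Lambda^{-1}\preceq0$.

**Lemma 12.** Let $\pi\propto e^{-V}$ be any log-concave law on $K$, with covariance $\Sigma$. Let $\nu\ge1$ be an integer, and suppose $\Lambda\succeq C_0(d/\nu)^2\Sigma^{-1}$, where $C_0$ is a universal constant. Then
$$\pi(\bar\phi_\Lambda>5\nu\ell)\le2e^{-\nu/8}.$$

*Proof.* Assume $\Sigma=I$, let $x\sim\pi$, and put $\zeta=1/(2d)$. We build convex cells $K=K_0\supset K_1\supset\dots\supset K_\nu\ni x$. We also build margins $c^j\in\mathbb R^m_{\ge0}$, with $c^0=0$, such that $s\ge c^j$ coordinatewise on $K_j$.

Let $z_j$ and $\Sigma_j$ be the mean and covariance of $\pi(\cdot|K_j)$. Put $c'=(1-\zeta)c^j+\zeta s(z_j)$.

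- If $s(x)\ge c'$, step $j$ *succeeds*. Set $K_{j+1}=K_j\cap\{s\ge c'\}$ and $c^{j+1}=c'$.
- Otherwise let $i$ be the first index with $s_i(x)<c_i'$. Let $K_{j+1}$ consist of the points of $K_j$ with the same first index, and set $c^{j+1}=c^j$.

*Many steps succeed.* The success region contains $(1-\zeta)K_j+\zeta z_j$. By convexity of $V$ and Jensen's inequality, its conditional probability is at least
$$(1-\zeta)^d\,\mathbb E\big[e^{\zeta(V(x)-V(z_j))}\,\big|\,K_j\big]\ge(1-\zeta)^d\ge\tfrac12 .$$
By Hoeffding's inequality, at least $\nu/4$ steps succeed, except with probability $e^{-\nu/8}$.

*The cells are large.* There are at most $(m+1)^\nu$ possible final cells. Put $A=\nu\log(e(m+1))$. Except with probability $e^{-\nu}$, we have $\pi(K_j)\ge e^{-A}$ for all $j$. From now on assume this event and the previous one.

*The cells are thin in few directions.* Consider the span of any $n$ eigenvectors of $\Sigma_j$, with eigenvalues $\lambda_1,\dots,\lambda_n$. The marginal of $\pi$ on this span is log-concave with identity covariance. By slicing, the marginal of $\pi(\cdot|K_j)$ has density at most $e^AC^n$. Its entropy is thus at least $-A-n\log C$. Its entropy is also at most $\frac12\sum\log(2\pi e\lambda_a)$.

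So $\sum_a\log(\sqrt{\lambda_a}/c_1)\ge-A$ for a universal $c_1>0$. Apply this to the eigenvalues below $c_1^2$. The matrix $R_j=\min(I,\Sigma_j^{1/2}/c_1)$, defined spectrally, then satisfies $\log\det R_j\ge-A$.

*The margins add up.* On $K_j$ the variable $s_i-c_i^j$ is nonnegative and log-concave, so its mean is at least its standard deviation. A successful step therefore increases the $i$th margin by at least $\zeta|\Sigma_j^{1/2}a_i|\ge c_1\zeta|R_ja_i|$.

Let $\bar R$ be the average of $R_j$ over the successful steps. Then $\bar R\preceq I$ and $\log\det\bar R\ge-A$. With $r=c_1\nu/(8d)$, we also have
$$s_i(x)\ge r|\bar Ra_i|\qquad\text{for all }i.$$
By monotonicity we may take $\Lambda=2r^{-2}I$. Evaluating $\Psi_x$ at $M=r^2\bar R^2/2$ gives
$$\bar\phi_\Lambda(x)\le\mathrm{tr}\bar R^2-d-2\log\det\bar R+m2^{-q}\le2A+1\le5\nu\ell .\qquad∎$$

Let $\pi_\alpha\propto e^{-\alpha\phi_0}$, with covariance $\Sigma_\alpha$. Thus $\pi_0$ is the uniform law. Given $\gamma$, put
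$$\nu=\lceil C\ell\sqrt d\,\gamma^{1/4}\rceil,\qquad\beta=1/(5\nu\ell). \tag{13}$$
Our choice of $q$ ensures $\beta\ge4m2^{-q}$.

**Proposition 13.** Suppose $\alpha=0$ or $N^{-O(1)}\le\alpha\le\beta$. Given $P$ with $\Sigma_\alpha^{-1}\preceq P\preceq\gamma\Sigma_\alpha^{-1}$ and a warm start, one can sample $\pi_\alpha$ with negligible error. The number of iterations is $\lesssim1/\beta$ if $\alpha=0$, and $\lesssim(\alpha\beta)^{-1/2}$ otherwise.

*Proof.* Put $\Lambda=C_0(d/\nu)^2P$ and $\pi\propto e^{-\beta\bar\phi_\Lambda}\pi_\alpha$. This is the target of system II or III. By Lemma 12, the set $\{\beta\bar\phi_\Lambda>1\}$ has negligible $\pi_\alpha$-measure. Hence $\pi\le2e\,\pi_\alpha$ everywhere, and $\pi_\alpha\le e\,\pi$ off that set.

The first inequality gives $\mathrm{Cov}(\pi)\preceq2e\Sigma_\alpha$, so
$$B=\beta^2\Lambda\preceq C_0d^2\gamma\nu^{-4}\Sigma_\alpha^{-1}\preceq C\,\mathrm{Cov}(\pi)^{-1}.$$
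This is (4). The second inequality shows that the start is at negligible distance from a warm start for $\pi$.

Sample $x$ from $\pi$ by Proposition 11. Accept it with probability $\frac12\min(1,e^{\beta\bar\phi_\Lambda(x)-1})$, which lies in $[1/(2e),1/2]$. For an exact sample from $\pi$, the accepted law is proportional to $\pi_\alpha\min(e^{-1},e^{-\beta\bar\phi_\Lambda})$. This is at negligible distance from $\pi_\alpha$.

The rejected law is at most $2\pi$, so after a rejection we repeat from the current point. Except with negligible probability, $O(\ell)$ attempts suffice. ∎

The case $\alpha=0$ proves **Theorem 2**.

## 7. Cold start

**Lemma 14 (partial rounding).** Let $N^{-O(1)}\le\alpha\le1$. From $\ell^{O(1)}$ independent samples of $\pi_\alpha$, one can compute in $\ell^{O(1)}$ iterations a matrix $P$ with $\Sigma_\alpha^{-1}\preceq P\lesssim\alpha^{-1}\Sigma_\alpha^{-1}$, except with negligible probability.

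*Proof.* Divide $n^2$ samples into $n$ groups of size $n$, where $n$ is a large power of $\ell$. Let $M_l$ be the average of $g_0^{-1}$ over group $l$, and put $P_0=\frac1n\sum_lM_l^{-1}$. The construction is affine covariant, so for the analysis we may assume $\Sigma_\alpha=I$ and mean zero.

*Upper bound.* Lemma 3 for linear functions, together with Lemma 4(a), gives $\mathbb E(\alpha g_0+I)^{-1}\gtrsim I$. These matrices lie between $0$ and $I$. By matrix Chernoff, their average over each group is $\gtrsim I$. Since $g_0^{-1}\succeq\alpha(\alpha g_0+I)^{-1}$, we get $M_l\gtrsim\alpha I$ for every $l$. Thus $P_0\lesssim\alpha^{-1}I$.

*Lower bound.* For a unit vector $\theta$ put $X=g_0^{-1}\theta$. By (T2), $|DX|\le\kappa|X|$ in the metric $g_0$. Integration by parts, justified by the cutoffs, and Lemma 8 for system I give
$$\|X\|^2=\mathbb E\,\theta^TX=-\mathbb E[(\theta^Tx)\,\delta X]\le\|\delta X\|\le C\kappa\|X\|.$$
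So $\mathbb EM_l\preceq bI$ with $b=C^2\kappa^2$. Operator convexity of the inverse gives $\mathbb E(M_l+bI)^{-1}\succeq I/(2b)$. These matrices lie between $0$ and $I/b$, and are dominated by $M_l^{-1}$. Matrix Chernoff gives $P_0\succeq I/(4b)$. Take $P=4bP_0$. ∎

### Proof of Theorem 1

*Initialization.* By Lemmas 4 and 5, a polylogarithmic multiple of $\phi_0$ is a self-concordant barrier with parameter $\lesssim d$. Standard path following from $x_0$ [NN94] finds its minimizer $x_*$ to negligible local error in $\lesssim\sqrt d\,(1+\log(R/r))$ Newton steps. Each step costs $\ell^{O(1)}$ iterations. Indeed, a Hessian–vector product requires one solve with $I+(q-1)\mathcal G$, and $g_0\asymp\nabla^2\phi_0$ is a preconditioner.

Take $\alpha_0=N^C$. Then $\pi_{\alpha_0}$ is at negligible distance from $\mathcal N(x_*,(\alpha_0\nabla^2\phi_0(x_*))^{-1})$. To see this, consider the Hessian ellipsoid of radius $N\alpha_0^{-1/2}$. Inside it, the cubic remainder of $\alpha_0\phi_0$ is $\lesssim N^3\alpha_0^{-1/2}$. By convexity, both laws have negligible mass outside it. We sample the Gaussian by a polynomial approximation to the inverse square root of the preconditioned Hessian.

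*Schedule.* Repeatedly replace $\alpha$ by
$$\alpha'=\alpha\Big(1-\frac1{4\sqrt{1+d\min(1,\alpha)}}\Big)$$
until $\alpha\le1/(4d\ell)$. Then make one last step to $\alpha'=0$. We claim that consecutive laws have bounded $\chi^2$-divergence in both directions.

Let $\psi(\alpha)=\log\int_Ke^{-\alpha\phi_0}$. Brascamp–Lieb with Lemma 4(b), and the varentropy bound, give
$$\psi''(\alpha)=\mathrm{Var}_{\pi_\alpha}\phi_0\le\min(2d/\alpha,\ d/\alpha^2).$$
For every step but the last, it follows that
$$\log\big(1+\chi^2(\pi_\alpha\|\pi_{\alpha'})\big)=\psi(2\alpha-\alpha')+\psi(\alpha')-2\psi(\alpha)=O(1).$$
The same holds with $\alpha$ and $\alpha'$ exchanged.

For the last step, let $t(x)\in[0,1)$ be the gauge of $K$ about $x_*$, and put $Y=\alpha(\phi_0-\phi_0(x_*))\ge0$. By Lemma 4(b), $e^{-\phi_0/(2d)}$ is concave. Hence $e^Y\le(1-t)^{-2\alpha d}\le(1-t)^{-1/(2\ell)}$, and
$$\mathbb E_{\pi_0}e^Y\le\big(\mathbb E_{\pi_0}(1-t)^{-1/2}\big)^{1/\ell}\le(2d)^{1/\ell}\le e.$$
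Then $\mathbb E_{\pi_0}e^{-Y}\ge1/e$, and both divergences are bounded. This proves the claim.

The claim has two consequences. By Markov's inequality, $\pi_\alpha$ is at negligible distance from a warm start for $\pi_{\alpha'}$. By Cauchy–Schwarz and the fourth-moment bound, $\Sigma_\alpha$ and $\Sigma_{\alpha'}$ agree up to constant factors. Every positive $\alpha$ in the schedule is $\gtrsim1/d$. So for $\alpha\le1$, Lemma 14 applied to $\pi_\alpha$ yields a matrix $P$ valid for $\pi_{\alpha'}$, with one fixed value $\gamma\asymp d$. Then (13) gives $\beta\asymp d^{-3/4}$.

*One phase.* We maintain two populations of $\ell^{O(1)}$ points. Their joint law stays at negligible distance from that of independent samples of the current $\pi_\alpha$.

If $\alpha'>\beta$, move every point to $\pi_{\alpha'}$ by Proposition 11 with system I. Otherwise, compute $P$ from the second population and move the first by Proposition 13. For every valid $P$, the output is at negligible distance from independent samples of $\pi_{\alpha'}$. It is therefore independent of the second population, up to negligible error. Now compute a new $P$ from the first population and move the second. In the last phase, move a single point and output it.

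*Cost.* There are $O(\ell)$ halvings of $\alpha$, each consisting of $O(\sqrt{1+d\min(1,\alpha)})$ phases. Up to polylogarithmic factors, one halving costs:

- $\sqrt d$ iterations, if $\alpha\ge1$;
- $\sqrt{1+\alpha d}/\alpha\lesssim\sqrt{d/\beta}$ iterations, if $\beta\le\alpha\le1$;
- $\sqrt{1+\alpha d}/\sqrt{\alpha\beta}\lesssim\sqrt{d/\beta}$ iterations, if $1/d\lesssim\alpha\le\beta$.

The last phase costs $\lesssim1/\beta$. Since $\sqrt{d/\beta}\asymp d^{7/8}$, Theorem 1 follows. ∎
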